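\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\bfx{{\mathbf x}} \def\bfy{{\mathbf y}} \def\bfz{{\mathbf z}}
\def\calF{{\mathcal F}} \def\calG{{\mathcal G}} \def\calO{{\mathcal O}}
\def\calS{{\mathcal S}} \def\calV{{\mathcal V}}
\def\dbA{{\mathbb A}} \def\dbC{{\mathbb C}} \def\dbP{{\mathbb P}}
\def\dbQ{{\mathbb Q}} \def\dbZ{{\mathbb Z}}
\def\eps{\varepsilon}
\def\le{\leqslant} \def\ge{\geqslant}

\begin{document}
\title[Paucity with exponents independent of the degree]{Paucity in Vinogradov systems and their relatives, with exponents independent of the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $0\le d<k$. We prove that the system
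\[
x_1^j+\ldots +x_k^j=y_1^j+\ldots +y_k^j\quad (1\le j\le k,\ j\ne k-d)
\]
has $O(X^{\lambda_d})$ non-diagonal integral solutions of height at most $X$, where $\lambda_d$ does not depend on $k$, and $\lambda_d\sim d$ as $d\to\infty$. In particular, Vinogradov's system of degree $k$ in $k+1$ pairs of variables has $O(X^C)$ non-diagonal solutions, for an absolute constant $C$.
\end{abstract}
\maketitle

\section{Introduction}
Let $J_{s,k}(X)$ count the solutions in integers $1\le x_i,y_i\le X$ of Vinogradov's system
\begin{equation}\label{1.1}
x_1^j+\ldots +x_s^j=y_1^j+\ldots +y_s^j\quad (1\le j\le k).
\end{equation}
A solution is \emph{diagonal} if $\bfy$ is a rearrangement of $\bfx$. The number of these is $T_s(X)=s!X^s+O(X^{s-1})$, and by Newton's identities there are no others when $s\le k$. When $s=k+1$, the non-diagonal solutions are the ideal solutions of the Prouhet--Tarry--Escott problem, and Vaughan and Wooley \cite[Theorem 1]{VW} proved that
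\begin{equation}\label{1.2}
J_{k+1,k}(X)-T_{k+1}(X)\ll X^{\sqrt{4k+5}+\eps}.
\end{equation}
Wooley \cite{W23} obtained similar estimates for systems from which one equation has been deleted. In all of these estimates the exponent is of order at least $\sqrt k$. We show that the dependence of the exponent on $k$ can be removed altogether.

For $k\ge 2$ and $0\le d<k$, let $I_{k,d}(X)$ count the solutions in integers $1\le x_i,y_i\le X$ of
\begin{equation}\label{1.3}
x_1^j+\ldots +x_k^j=y_1^j+\ldots +y_k^j\quad (1\le j\le k,\ j\ne k-d).
\end{equation}
The symbols $C_1,C_2,\ldots$ denote effectively computable positive absolute constants.

\begin{theorem}\label{t1.1}
Whenever $k\ge 2$ and $0\le d<k$, one has
\[
I_{k,d}(X)-T_k(X)\ll X^{\lambda_d},\qquad\text{where}\qquad \lambda_d=d+C_1\frac{d+1}{\log (d+2)}.
\]
\end{theorem}

The case $d=0$ replaces the exponent in (\ref{1.2}) by a constant.

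\begin{corollary}\label{c1.2}
For every $k\ge 1$, one has $J_{k+1,k}(X)=T_{k+1}(X)+O(X^{C_2})$.
\end{corollary}

For large $k$, the theorem also gives an asymptotic formula for almost all choices of the deleted equation.

\begin{corollary}\label{c1.3}
If $0\le d\le k-C_3k/\log k$, then $I_{k,d}(X)=k!X^k+O(X^{k-1})$.
\end{corollary}

If one is content to lose a constant factor in the exponent, the equations in (\ref{1.3}) of degree exceeding $k-d$ are not needed.

\begin{theorem}\label{t1.4}
Whenever $s>k\ge 1$, one has $J_{s,k}(X)-T_s(X)\ll X^{C_4(s-k)}$.
\end{theorem}

Suppose that (\ref{1.1}) has a non-diagonal integral solution with $s=k+1$. By translating and dilating it, and adjoining pairs of equal variables, one finds that $J_{s,k}(X)-T_s(X)\gg X^{s-k+1}$ for all $s>k$. For such $k$, the exponents in Corollary \ref{c1.2} and Theorem \ref{t1.4} are therefore best possible apart from the values of the constants.

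The closest earlier result is \cite[Theorem 1.1]{W23}. It states that for $k\ge 3$ and $0\le d<k/2$ one has $I_{k,d}(X)-T_k(X)\ll X^{\gamma_{k,d}+\eps}$, with
\[
\gamma_{k,d}=\min_{2\le r\le k}\Bigl( r+\frac kr+\sum_{l=1}^r\max\{d-l+1,0\}\Bigr) .
\]
This yields paucity for $d$ up to about $k/4$. The refinements in \cite[Theorem 5.1]{W23} and, for $d=1$, in \cite[Theorem 2]{VW} lower the exponent by at most $1$. Since $\gamma_{k,d}\ge 2\sqrt k+2d-1$, while $\lambda_d\le 2d+O(1)$, Theorem \ref{t1.1} improves these bounds for every $d<k/2$ once $k$ exceeds an absolute constant. Our constants are large, and for small $k$ the earlier bounds remain stronger. Exponents of order $\sqrt k$ also occur in Wooley's recent work \cite{W26} on the Br\"udern--Robert system. We do not obtain an exponent that is bounded uniformly in $d$ as well as $k$, and we describe the obstacle in \S6.

As in \cite{VW,W23}, the starting point is that $\prod (t-x_i)-\prod (t-y_i)$ has degree at most $d$. Those papers exploit this through divisibility. We use it to show that a subvariety of the solution set, of large dimension $n$ and not contained in the diagonal, has degree at least roughly $(n^{11/12}k^{1/12})^n$. Near the diagonal, certain linear forms in $\bfx-\bfy$ degenerate to the residues of a rational function with poles at the $y_i$. These residues acquire poles of high order when the $y_i$ coalesce, and this forces the degree to be large. The determinant method then disposes of the $n$-th dimension at a cost of roughly $n^{-11/12}k^{-1/12}$ in the exponent, and the sum of these costs is bounded.

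Several ingredients come from elsewhere. The determinant method is due to Bombieri and Pila \cite{BP} and, in its $p$-adic form, to Heath-Brown \cite{HB}. Salberger and Wooley \cite{SW} applied it to paucity problems in combination with lower bounds for degrees of subvarieties. The idea of comparing auxiliary varieties as a composite modulus is altered one prime at a time is Salberger's \cite{Sal}. The residue map that we use was studied on the full parameter space by Gendron and Tahar \cite{GT}, who computed its degree, and by Chen and Prado \cite{CP}. Here we need lower bounds for its degree on arbitrary subvarieties.

In \S2 we collect facts about intersection numbers and residues. These are applied to families of rational functions in \S3, and the degree bounds follow in \S4. The counting argument occupies \S5. The results stated above are deduced in \S6, which closes with some remaining problems.

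Throughout, $X$ is large and $\eps$ is an arbitrary positive number. Unless we say otherwise, implied constants may depend on $k$, $s$ and $\eps$. Varieties are taken over $\dbC$, and the degree of an affine variety is that of its projective closure.

\section{Intersection numbers and residues}
In this section and the next, $K$ is a finitely generated extension of $\dbC$ of transcendence degree $w$. A \emph{space} is a finite dimensional $\dbC$-subspace of $K$. A \emph{valuation} is the order of vanishing $v=v_E$ along a prime divisor $E$ on a smooth projective model of $K$. We write $\calO$ for its valuation ring, $\pi$ for a uniformiser and $K_v=\dbC(E)$ for its residue field, and we denote reduction by a bar. For a non-zero polynomial $R\in K[t]$, let $v(R)$ be the least valuation of a coefficient. For a non-zero space $L$, let $v(L)$ be the least valuation of an element, and let $L_v\subseteq K_v$ be the reduction of $\pi^{-v(L)}L$.

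Given finitely many non-zero spaces and valuations, we choose a smooth projective model on which the valuations are represented by divisors, and on which the rational maps defined by the spaces are morphisms. Each divisor $D_L=-\sum_Ev_E(L)E$ is then free of base points, and so is nef. We put
\[
[L_1,\ldots ,L_w]=D_{L_1}\cdots D_{L_w}.
\]
This is the intersection index of Kaveh and Khovanskii \cite{KK}. Inside such a symbol, $L^a$ means that $L$ is repeated $a$ times. We take the symbol to be $1$ when $w=0$, and to be $0$ when one of its entries is the zero space.

The index is a non-negative integer. It is independent of the model, and is unchanged when an entry is multiplied by an element of $K^\times$. One has $[L^w]>0$ if and only if the quotients of elements of $L$ generate a field of transcendence degree $w$. If $L$ is spanned by homogeneous coordinates of a projective variety with function field $K$, then $[L^w]$ is the degree of that variety.

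Let $w\ge 1$, $f\in K^\times$ and $a\in\dbZ$. Intersecting $aD_L+\operatorname{div}f$ with $D_{M_2}\cdots D_{M_w}$ gives
\begin{equation}\label{2.1}
a[L,M_2,\ldots ,M_w]=\sum_v\bigl( v(f)-av(L)\bigr) [(M_2)_v,\ldots ,(M_w)_v],
\end{equation}
where $v$ runs over the prime divisors of the model, and the symbols on the right are formed in $K_v$. When $a=1$ and $f\in L$, no term is negative. Hence, for every valuation $v$,
\begin{equation}\label{2.2}
[L,M_2,\ldots ,M_w]\ge \bigl( v(f)-v(L)\bigr) [(M_2)_v,\ldots ,(M_w)_v]\qquad (0\ne f\in L).
\end{equation}
Next, suppose that $a,b\ge 0$ are integers, that $g\in K^\times$, and that $av(L)\le v(g)+bv(M)$ for all $v$. Then $aD_L-bD_M+\operatorname{div}g$ is effective, whence
\begin{equation}\label{2.3}
a[L,M_2,\ldots ,M_w]\ge b[M,M_2,\ldots ,M_w].
\end{equation}
In particular, the index does not increase when an entry is replaced by a subspace.

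We also need the reverse Khovanskii--Teissier inequality of Lehmann and Xiao \cite{LX}, in the form given by Jiang and Li \cite[Theorem 1.1]{JL}. If $A,B,C$ are nef divisors on a projective variety of dimension $w$, and $0<i<w$, then
\begin{equation}\label{2.4}
(A^w)(B^i\cdot C^{w-i})\le \binom wi(B^i\cdot A^{w-i})(A^i\cdot C^{w-i}).
\end{equation}

\begin{lemma}\label{l2.1}
Let $u_1,\ldots ,u_N\in K^\times$. Let $\Psi$ be their span, and let $\Phi$ be the span of their reciprocals.
\begin{enumerate}
\item[(i)] A positive index remains positive when an entry $\Psi$ is replaced by $\Phi$.
\item[(ii)] Put $t_i=[\Psi^i,\Phi^{w-i}]$. If $t_w>0$, then $t_i\le (2e)^wt_0t_w$ for $0<i<w$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $v(\Psi)=\min v(u_l)$ and $v(\Phi)=-\max v(u_l)$. It follows that
\[
(N-1)v(\Phi)\le -v(u_1\cdots u_N)+v(\Psi),
\]
and so (i) is a consequence of (\ref{2.3}).

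For (ii), relabel so that $u_1/u_N,\ldots ,u_w/u_N$ are algebraically independent. Let $F_l$ be the span of $1$ and $u_l/u_N$, and put $A=D_{F_1}+\ldots +D_{F_w}$. The associated map to $(\dbP^1)^w$ is dominant, so $A^w\ge w!$. Since $u_NF_l\subseteq \Psi$ and $u_l^{-1}F_l\subseteq \Phi$, we have
\[
D_\Psi^i\cdot A^{w-i}\le w^{w-i}t_w\qquad\text{and}\qquad A^i\cdot D_\Phi^{w-i}\le w^it_0.
\]
Thus (\ref{2.4}) gives $w!\,t_i\le 2^ww^wt_0t_w$, which suffices.
\end{proof}

The next two lemmas are elementary. Residues are always taken at finite points.

\begin{lemma}\label{l2.2}
Let $A$ and $B$ be non-zero polynomials over a field of characteristic zero. If $B$ has more than $\deg A+1$ distinct roots, then $A/B$ has a non-zero residue.
\end{lemma}

\begin{proof}
Let $B$ have degree $b$ and $\nu$ distinct roots, so that $b\ge \nu\ge \deg A+2$. If all residues vanish, then $A/B=H'$ for a rational function $H$ that vanishes at infinity to order $b-\deg A-1$. But $H$ has at most $b-\nu$ poles, counted with multiplicity. Hence $\nu\le \deg A+1$, a contradiction.
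\end{proof}

\begin{lemma}\label{l2.3}
Let $v$ be a valuation and let $A,B\in \calO[t]$. Suppose that $\overline B\ne 0$ and that $B$ splits over $K$. For $\beta\in K_v$, the sum of the residues of $A/B$ at the roots $u\in\calO$ of $B$ with $\overline u=\beta$ lies in $\calO$, and it reduces to the residue of $\overline A/\overline B$ at $\beta$.
\end{lemma}

\begin{proof}
Up to a unit, $B$ is a product of factors $t-u$ with $u\in\calO$ and factors $1-t/u$ with $u\notin\calO$. So $B=B_1B_2$ in $\calO[t]$, where $B_1$ is monic, $\overline B_1=(t-\beta)^b$ and $\overline B_2(\beta)\ne 0$. We may suppose that $b\ge 1$. Then $B_2$ is a unit in the local ring $\calO[t]/(B_1)$. Hence $A/B=A_1/B_1+A_2/B_2$, with $A_1,A_2\in\calO[t]$ and $\deg A_1<b$. The sum in question is the coefficient of $t^{b-1}$ in $A_1$, and the residue of $\overline A/\overline B$ at $\beta$ is the same coefficient of $\overline A_1$.
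\end{proof}

\section{Coalescing poles}
A \emph{configuration} over $K$ is an expression
\begin{equation}\label{3.1}
G(t)=\frac{R(t)}{t^\sigma (t-u_1)\cdots (t-u_N)},
\end{equation}
where $\sigma\in\dbZ$, $N\ge 1$, $u_l\in K^\times$, $R\in K[t]$ and $R(0)\ne 0$. The $u_l$ need not be distinct, and we do not cancel common factors. Put $\rho=\deg R$. Let $\Psi=\Psi(G)$ and $\Phi=\Phi(G)$ be as in Lemma \ref{l2.1}, and let $\Lambda=\Lambda(G)$ be the span of the residues of $G$. We say that $G$ is \emph{full} if $[\Psi^w]>0$. Our aim in this section is to bound from below the quantity
\[
\calV(G)=\max_{0\le a\le w}[\Lambda^a,\Psi^{w-a}].
\]

For $\xi,\xi'\in K^\times$, replacing $u_l$ by $u_l/\xi$ and $R(t)$ by $\xi'R(\xi t)$ multiplies each of $\Psi,\Phi,\Lambda$ by a scalar, and so changes no index. Given a valuation $v$, we may therefore \emph{normalise} $G$ so that $v(\Psi)=v(R)=0$. Let $b$ be the number of indices $l$ with $\overline u_l=0$, and let $c$ be the order of vanishing of $\overline R$ at $0$. Reducing (\ref{3.1}) and collecting the powers of $t$, we obtain a configuration $G_v$ over $K_v$. Its parameters satisfy
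\begin{equation}\label{3.2}
\sigma_v=\sigma+b-c,\qquad N_v=N-b,\qquad \rho_v\le \rho-c,
\end{equation}
and $\Psi(G_v)=\Psi_v$. Note that $\Phi(G_v)$ and $\Lambda(G_v)$ will usually differ from $\Phi_v$ and $\Lambda_v$.

\begin{lemma}\label{l3.1}
Let $\sigma\ge 1$ and let $v$ be a valuation. Suppose either that $\rho=0$, or that $G$ is normalised at $v$ with $b\ge 1$ and $c=0$. Then $\Lambda\ne 0$ and
\[
v(\Lambda)\le v\Bigl( \frac{R(0)}{u_1\cdots u_N}\Bigr) +(\sigma-1)v(\Phi).
\]
\end{lemma}

\begin{proof}
Choose $u$ among the $u_l$ with $v(u)$ maximal, so that $v(u)=-v(\Phi)$. The function $uG(ut)$ has the same residues as $G$, and
\[
uG(ut)=\pm \frac{R(0)u^{1-\sigma}}{u_1\cdots u_N}\cdot \frac{R(ut)/R(0)}{t^\sigma\prod_l(1-ut/u_l)}.
\]
Under either hypothesis, the numerator of the last fraction lies in $\calO[t]$ and reduces to $1$. Its denominator lies in $\calO[t]$, and reduces to a non-zero polynomial vanishing at both $0$ and $1$. By Lemmas \ref{l2.2} and \ref{l2.3}, some sum of residues of this fraction is a unit. The lemma follows.
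\end{proof}

Combining this with (\ref{2.3}), we see that
\begin{equation}\label{3.3}
[\Lambda,M_2,\ldots ,M_w]\ge (\sigma-1)[\Phi,M_2,\ldots ,M_w]\qquad\text{when $\rho=0$ and $\sigma\ge 1$.}
\end{equation}
We next compare a configuration with its reductions.

\begin{lemma}\label{l3.2}
Let $v$ be a valuation with $b\ge 1$. Then $\calV(G)\ge \calV(G_v)$. If in addition $\sigma\ge 1$, $c=0$ and $\Lambda(G_v)\ne 0$, then for every non-zero space $\Theta$ and $0\le a<w$ one has
\begin{equation}\label{3.4}
[\Lambda^{a+1},\Theta^{w-1-a}]\ge \sigma[\Lambda(G_v)^a,\Theta_v^{w-1-a}].
\end{equation}
\end{lemma}

\begin{proof}
Normalise $G$ at $v$, and let $M\subseteq\Lambda$ be spanned by the sums of residues occurring in Lemma \ref{l2.3}. If $\Lambda(G_v)\ne 0$, that lemma gives $v(M)=0$ and $M_v=\Lambda(G_v)$. Applying (\ref{2.2}) to an element $u_l\in\Psi$ with $v(u_l)\ge 1$, we obtain
\[
[\Lambda^a,\Psi^{w-a}]\ge [\Psi,M^a,\Psi^{w-1-a}]\ge [\Lambda(G_v)^a,\Psi(G_v)^{w-1-a}]\qquad (0\le a<w).
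\]
If $\Lambda(G_v)=0$, only the case $a=0$ is needed, and this does not involve $M$. The first assertion follows.

Under the additional hypotheses, we have $v(R(0))=0$, $v(u_1\cdots u_N)\ge 1$ and $v(\Phi)\le -1$. So Lemma \ref{l3.1} gives $v(\Lambda)\le -\sigma$. The left side of (\ref{3.4}) is at least $[\Lambda,M^a,\Theta^{w-1-a}]$, and we apply (\ref{2.2}) to an element of $M$ of valuation $0$.
\end{proof}

\begin{lemma}\label{l3.3}
Let $G$ be full, with $w\ge 1$. Then there is a valuation $v$ with $b\ge 1$ for which $G_v$ is full. If moreover $\sigma\ge 1$, $c=0$ and $w>\rho$, then $\calV(G)\ge \sigma\calV(G_v)$.
\end{lemma}

\begin{proof}
Apply (\ref{2.1}) with $a=1$, $f=u_1$ and every space equal to $\Psi$. The left side is positive, so some $v$ has $v(u_1)>v(\Psi)$ and $[\Psi_v^{w-1}]>0$. This is the first assertion.

Since $G_v$ is full, the $\overline u_l$ take at least $w$ distinct non-zero values. Under the further hypotheses we have $\sigma_v\ge 1$, so the denominator of $G_v$ has at least $w+1>\rho_v+1$ distinct roots. Hence $\Lambda(G_v)\ne 0$ by Lemma \ref{l2.2}, and we apply (\ref{3.4}) with $\Theta=\Psi$.
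\end{proof}

Iteration gives our first lower bound.

\begin{lemma}\label{l3.4}
Let $G$ be full, and suppose that $\rho\le d$, $\sigma\ge \rho-d$ and $w\ge d+1$. Then $\calV(G)\ge (w-d-1)!$.
\end{lemma}

\begin{proof}
We prove by induction on $w$ that, for any full configuration and any integers $\tau,j$ with $\sigma\ge\tau$ and $\tau+w-\rho>j$, one has
\begin{equation}\label{3.5}
\calV(G)\ge \prod_{\max\{\tau,1\}\le q\le j}q.
\end{equation}
The lemma is the case $\tau=\rho-d$ and $j=w-d-1$.

If $\tau>j$, the product is empty and (\ref{3.5}) holds because $G$ is full. Otherwise $w>\rho\ge 0$. Take $v$ as in Lemma \ref{l3.3}, and put $\tau'=\tau+1-c$. By (\ref{3.2}) we have $\sigma_v\ge\tau'$ and $\tau'+(w-1)-\rho_v>j$, so (\ref{3.5}) holds for $G_v$ and $\tau'$. If $c\ge 1$ or $\tau\le 0$, then $\max\{\tau',1\}\le\max\{\tau,1\}$, and the inequality $\calV(G)\ge\calV(G_v)$ suffices. In the remaining case $\tau'=\tau+1$, and Lemma \ref{l3.3} gives $\calV(G)\ge\tau\calV(G_v)$, as required.
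\end{proof}

Lemma \ref{l3.4} alone would leave a term of order $\log k$ in the exponent of Theorem \ref{t1.1}. To remove it, we need a bound that improves as $N$ grows. This comes from a dichotomy. If many of the $u_l$ can be made to vanish at once, we obtain a pole of very high order at the origin. If they cannot, then they vanish along many different divisors, and $[\Phi^w]$ is large.

\begin{lemma}\label{l3.5}
Let $G$ be full, with $\rho=0$, $\sigma\ge 2$ and $w\ge 2$. Put $\kappa=\sigma+N$. Then
\[
\calV(G)\ge \bigl( \sigma^{5/6}\kappa^{1/6}/22\bigr)^w.
\]
\end{lemma}

\begin{proof}
Put $\theta=(\kappa/\sigma)^{1/2}$, so that the required bound is $(\sigma\theta^{1/3}/22)^w$. Write $t_i=[\Psi^i,\Phi^{w-i}]$. By Lemma \ref{l2.1}(i) we have $t_0\ge 1$, and by (\ref{3.3}),
\begin{equation}\label{3.6}
\calV(G)\ge [\Lambda^w]\ge (\sigma/2)^wt_0.
\end{equation}
This suffices if $\theta\le 4$, so suppose that $\theta>4$. Put $i_0=\lfloor w/2\rfloor\ge w/3$ and
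\[
\omega_i(v)=[\Psi_v^i,\Phi_v^{w-1-i}]\qquad (i_0\le i<w).
\]

Suppose first that for some such $i$ there is a valuation $v$ with $\omega_i(v)>0$ and $b\ge\sigma\theta$. Here $c=\rho_v=0$ and $\sigma_v=\sigma+b$, and $\Lambda(G_v)\ne 0$ by Lemma \ref{l2.2}. We apply (\ref{3.3}) to $G$, then (\ref{3.4}) with $\Theta=\Phi$, and then (\ref{3.3}) to $G_v$. This gives
\begin{align*}
[\Lambda^w]&\ge (\sigma-1)^{w-1-i}[\Lambda^{i+1},\Phi^{w-1-i}]\\
&\ge (\sigma-1)^{w-i}[\Lambda(G_v)^i,\Phi_v^{w-1-i}]\\
&\ge (\sigma-1)^{w-i}(\sigma\theta)^i[\Phi(G_v)^i,\Phi_v^{w-1-i}].
\end{align*}
Since $\Psi(G_v)=\Psi_v$ and $\omega_i(v)>0$, the last index is a positive integer by Lemma \ref{l2.1}(i). Thus $\calV(G)\ge (\sigma/2)^w\theta^{w/3}$, which is enough.

We may now suppose that $b<\sigma\theta$ whenever $i_0\le i<w$ and $\omega_i(v)>0$. Fix such an $i$, and sum (\ref{2.1}) over $f=u_1,\ldots ,u_N$ to obtain
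\[
Nt_{i+1}=\sum_v\omega_i(v)\sum_{l=1}^N\bigl( v(u_l)-v(\Psi)\bigr) .
\]
The inner sum has $b$ non-zero terms, each at most $-v(\Phi)-v(\Psi)$. Two applications of (\ref{2.1}) with $f=1$ therefore give
\[
Nt_{i+1}\le \sigma\theta\sum_v\omega_i(v)\bigl( -v(\Phi)-v(\Psi)\bigr) =\sigma\theta(t_i+t_{i+1}).
\]
As $N=\sigma(\theta^2-1)$ and $\theta>4$, it follows that $t_i\ge \frac12\theta t_{i+1}$. Hence $t_{i_0}\ge 2^{-w}\theta^{w/3}t_w$. On the other hand, Lemma \ref{l2.1}(ii) gives $t_{i_0}\le (2e)^wt_0t_w$. So $t_0\ge (4e)^{-w}\theta^{w/3}$, and the lemma follows from (\ref{3.6}), because $8e<22$.
\end{proof}

To exploit this estimate, we spend about half of the available dimensions on making $\sigma$ large.

\begin{lemma}\label{l3.6}
Let $d\ge 0$ and $a\ge 2$ be integers. Let $G$ be full, with $\rho=0$, $\sigma\ge -d$ and $w\ge 2a+d+1$. Then, with $\kappa=\sigma+N$, one has
\[
\calV(G)\ge \bigl( a^{11/6}\kappa^{1/6}/60\bigr)^a.
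\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{l3.3} in succession $w-a\ge a+d+1$ times. By (\ref{3.2}), each step preserves $\kappa$ and the condition $\rho=0$, and increases $\sigma$ by at least $1$. By Lemma \ref{l3.2}, no step increases $\calV$. For $1\le q\le a$ we have $\sigma\ge q$ before step $d+1+q$, so that this step divides $\calV$ by at least $q$. We arrive at a full configuration $G'$ over a field of transcendence degree $a$, with $\sigma\ge a$ and $\calV(G)\ge a!\,\calV(G')$. Now apply Lemma \ref{l3.5} to $G'$, and use the inequalities $a!\ge (a/e)^a$ and $22e<60$.
\end{proof}

\section{The degrees of subvarieties}
Let $V_{k,d}\subseteq\dbA^{2k}$ be defined by (\ref{1.3}). Let $W_{k,d}\supseteq V_{k,d}$ be defined by those equations of (\ref{1.3}) with $j<k-d$. Put
\[
P_\bfx(t)=\prod_{i=1}^k(t-x_i)\qquad\text{and}\qquad Q(t)=P_\bfx(t)-P_\bfy(t).
\]
Newton's identities show that $\deg Q\le d$ on $W_{k,d}$. A point is diagonal precisely when $Q=0$. We call an irreducible variety \emph{non-diagonal} if it contains a point with $Q\ne 0$. The following lemma connects such varieties with the configurations of \S3.

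\begin{lemma}\label{l4.1}
Let $K$ have transcendence degree $w+1$. Let $L\subseteq K$ be a space containing elements $x_i,y_i$ $(1\le i\le k)$ for which $Q\ne 0$. Suppose that $v$ is a valuation with $v(L)=0$ and $v(Q)=\mu>0$, that $L_v$ is spanned by the $\overline x_i$ and $\overline y_i$, and that $[L_v^w]>0$. Put $Q_0=\pi^{-\mu}Q$. Then $G=\overline Q_0/\overline P_\bfy$ is a full configuration over $K_v$, and $[L^{w+1}]\ge\calV(G)$.
\end{lemma}

\begin{proof}
Since $\overline P_\bfx=\overline P_\bfy$, we may relabel so that $\overline x_i=\overline y_i$ for every $i$. Thus $\Psi(G)=L_v$, and $G$ is full. As $Q\ne 0$, some $f=x_i-y_i$ is non-zero, and $v(f)\ge 1$.

Consider the identity
\[
\frac{t(Q_0'P_\bfy-Q_0P_\bfy')}{P_\bfx P_\bfy}=\pi^{-\mu}\sum_{i=1}^k\Bigl( \frac{t}{t-x_i}-\frac{t}{t-y_i}\Bigr) .
\]
The left side reduces to $tG'(t)=(tG)'-G$, whose residues are the negatives of those of $G$. By Lemma \ref{l2.3}, for each $\beta\in K_v$ the element
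\[
\pi^{-\mu}\sum_{i:\ \overline y_i=\beta}(y_i-x_i)
\]
lies in $\calO$ and reduces to the residue of $G$ at $\beta$. So if $\Lambda(G)\ne 0$, there is a space $M\subseteq L$ with $M_v=\Lambda(G)$. By (\ref{2.2}), applied to $f$, we find that
\[
[L^{w+1}]\ge [L,M^a,L^{w-a}]\ge [\Lambda(G)^a,\Psi(G)^{w-a}]\qquad (0\le a\le w).
\]
If $\Lambda(G)=0$, only the case $a=0$ is needed, and this does not involve $M$.
\end{proof}

We apply this lemma in two ways. In the first, we reach the diagonal by imposing the deleted equation.

\begin{lemma}\label{l4.2}
Let $Z\subseteq V_{k,d}$ be an irreducible non-diagonal variety of dimension $n\ge d+3$. Then $\deg Z\ge (n-d-3)!$.
\end{lemma}

\begin{proof}
Let $Z'\subseteq\dbP^{2k-1}$ be the closure of the projection of $Z$ from the origin. Its dimension $w+1$ is at least $n-1$, and $\deg Z'\le\deg Z$. Take $K=\dbC(Z')$, regard the homogeneous coordinates $x_i,y_i$ as elements of $K$, and let $L$ be their span. Since $Q\ne 0$, the element
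\[
h=\sum_{i=1}^k(x_i^{k-d}-y_i^{k-d})
\]
is non-zero. By (\ref{2.1}) with $f=h$ and $a=k-d$, there is a valuation $v$ with $v(h)>(k-d)v(L)$ and $[L_v^w]>0$. Rescale the coordinates so that $v(L)=0$. Then the first $k$ power sums of $\overline\bfx$ and $\overline\bfy$ agree, and so $v(Q)>0$.

Lemma \ref{l4.1} now supplies a full configuration $G$ with $\calV(G)\le\deg Z$. If $\overline Q_0$ vanishes to order $c$ at $0$, then $\rho\le d-c$ and $\sigma\ge -c\ge\rho-d$. Since $w\ge n-2$, the conclusion follows from Lemma \ref{l3.4}.
\end{proof}

In the second application we hold $Q$ fixed and let the variables tend to infinity. This is more wasteful, but it produces a configuration with $\rho=0$.

\begin{lemma}\label{l4.3}
Let $Z\subseteq W_{k,d}$ be an irreducible non-diagonal variety of dimension $n\ge 4d+8$. Then
\[
(\deg Z)^{1/n}\ge \tfrac1{36}\,n^{11/12}k^{1/12-(3d+5)/n}.
\]
\end{lemma}

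\begin{proof}
Let $Q_1\in\dbC[t]$ be a non-zero value taken by $Q$ on $Z$, and let $d_1\le d$ be its degree. On $Z$, the condition $Q=Q_1$ consists of $d+1$ equations of degree at most $k$. Let $Z_1$ be an irreducible component of the set that they define, and let $w+1$ be its dimension. Then $w\ge n-d-2$, and B\'ezout's inequality gives $\deg Z_1\le k^{d+1}\deg Z$. On $Z_1$, each $\bfy$ corresponds to finitely many $\bfx$, so $w+1\le k$. In particular, $n\le k+d+1$ and $d<k/2$.

Take $K=\dbC(Z_1)$, and let $L$ be the span of $1$ and the coordinates. By (\ref{2.1}) with $f=1$, there is a valuation $v$ with $v(L)<0$ and $[L_v^w]>0$. Multiply $L$ and the coordinates by $\xi=\pi^{-v(L)}$, noting that $\overline\xi=0$. The polynomial $Q$ becomes $\xi^kQ_1(t/\xi)$, in which the coefficient of $t^j$ is a constant multiple of $\xi^{k-j}$. Thus Lemma \ref{l4.1} applies, and $\overline Q_0$ is a constant multiple of $t^{d_1}$. We obtain a full configuration $G$ with
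\[
\calV(G)\le\deg Z_1,\qquad \rho=0,\qquad \sigma\ge -d,\qquad \sigma+N=k-d_1\ge k/2.
\]

Put $a=\lfloor (n-2d-3)/2\rfloor$. Then $w\ge 2a+d+1$ and $2\le n/4\le a\le n/2\le k$. Writing $U=a^{11/12}k^{1/12}$, we deduce from Lemma \ref{l3.6} that
\[
\deg Z\ge k^{-d-1}68^{-a}U^{2a}.
\]
Since $1\le U\le k$ and $2a\ge n-2d-4$, the right side is at least $k^{-3d-5}(U/9)^n$. The lemma follows because $U\ge \frac14n^{11/12}k^{1/12}$.
\end{proof}

\section{Counting integral points}
We now convert lower bounds for degrees into upper bounds for the number of integral points. A direct iteration of the $p$-adic determinant method would use a fresh modulus in each dimension, and would replace $\delta_n$ by $n\delta_n$ in the conclusion below. This loss would be fatal, so we arrange for the same primes to serve in every dimension.

\begin{lemma}\label{l5.1}
Let $V\subseteq\dbA^m$ be an algebraic set, let $\calS\subseteq V\cap\dbZ^m$, and let $1\ge\delta_1\ge\ldots\ge\delta_m>0$. Suppose that whenever $\delta_n<1$, every irreducible subvariety of $V$ of dimension $n$ that meets $\calS$ has degree at least $(2/\delta_n)^n$. Then the set $\calS(X)=\calS\cap[-X,X]^m$ satisfies
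\[
\operatorname{card}\calS(X)\ll X^{\delta_1+\ldots+\delta_m+\eps},
\]
where the implied constant depends on $V$, the $\delta_n$ and $\eps$.
\end{lemma}

\begin{proof}
Fix a small number $\eta>0$. In this proof, \emph{bounded} means bounded in terms of $V$, the $\delta_n$ and $\eta$, and implied constants have the same dependence. All primes are taken from the interval $[X^\eta,2X^\eta]$. For a set $A$ of such primes, $q_A$ denotes their product.

\smallskip
\emph{Step 1: auxiliary hypersurfaces.} Let $Z\subseteq V$ be irreducible, of dimension $n\ge 1$ and bounded degree $D$. We claim that there is an integral polynomial $\Delta_Z$ of bounded degree, with coefficients of size $X^{O(1)}$ and not vanishing identically on $Z$, that has the following property.
\begin{quote}
$(*)$ If $\bfz\in Z\cap\calS(X)$, and $q_B\ge X^{\delta_n+\eta}$ is coprime to $\Delta_Z(\bfz)$, then the points of $Z\cap\calS(X)$ congruent to $\bfz$ modulo $q_B$ lie on a hypersurface of bounded degree that does not contain $Z$.
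\end{quote}

Relabel the coordinates so that $z_1,\ldots ,z_n$ are algebraically independent on $Z$. For $i>n$, let $f_i(z_1,\ldots ,z_n,z_i)$ be an irreducible polynomial vanishing on $Z$; its degree is at most $D$. Consider the polynomials in these $n+1$ variables, of degree at most $\deg f_i$, that vanish on $Z\cap\calS(X)$. By Cramer's rule, they form a vector space with a basis of integral polynomials having coefficients of size $X^{O(1)}$. If for some $i$ one of these basis elements does not vanish on $Z$, we take it as $\Delta_Z$, and $(*)$ is vacuous. Otherwise each space is spanned by $f_i$, which we may therefore take to be integral with coefficients of size $X^{O(1)}$. In this case we put $\Delta_Z=\prod_{i>n}\partial f_i/\partial z_i$.

We verify $(*)$. If $\delta_n=1$, the residue class contains only one point of $\calS(X)$, and a hyperplane will do. So suppose that $\delta_n<1$, whence $D^{1/n}\ge 2/\delta_n$. Let $r$ be a large integer. A generic linear map takes $Z$ birationally to a hypersurface of degree $D$ in $\dbA^{n+1}$. We may therefore choose
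\[
H=\binom{r+n+1}{n+1}-\binom{r-D+n+1}{n+1}=\frac{Dr^n}{n!}+O(r^{n-1})
\]
monomials of degree at most $r$ that are linearly independent on $Z$. Evaluate them at any $H$ of the points described in $(*)$. The resulting determinant is an integer of absolute value at most $H!X^{rH}$.

Let $p\in B$. By Hensel's lemma, the coordinates of each of these points $\bfz'$ are given by fixed power series over $\dbZ_p$ in the differences $z_1'-z_1,\ldots ,z_n'-z_n$, all of which are divisible by $p$. On expanding the determinant, we see that it is divisible by $p^\nu$, where $\nu$ is the least possible sum of the degrees of $H$ distinct monomials in $n$ variables. Here
\[
\nu=\frac n{n+1}(n!H)^{1/n}H+O(H)\ge \bigl( r/\delta_n-O(1)\bigr) H.
\]
For a suitable bounded $r$, we thus have $q_B^\nu\ge X^{(r+1)H}>H!X^{rH}$. So all such determinants vanish. Some non-trivial combination of the chosen monomials therefore vanishes at all the points in question, and $(*)$ follows.

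\smallskip
\emph{Step 2: lowering the dimension.} Put
\[
a_m=0,\qquad a_{n-1}=\lceil\delta_n/\eta\rceil+m-n+1\quad (1\le n\le m).
\]
Then $a_{n-1}\ge a_n+1$ and $\eta a_{n-1}\ge\delta_n+\eta$. For $0\le n\le m$, each set $A$ of $a_n$ primes and each $\bfz\in\calS(X)$, we shall construct a family $\calF_n(A,\bfz)$ that depends only on $A$ and on $\bfz$ modulo $q_A$. It will consist of boundedly many irreducible subvarieties of $V$, of bounded degree and of dimension at most $n$. We say that $A$ is \emph{$n$-good} for $\bfz$ if $\bfz$ lies on a member of $\calF_n(A,\bfz)$. We require that there be a bounded number $b_n$ such that, for every $\bfz\in\calS(X)$, each set of $b_n$ primes has an $n$-good subset.

Suppose that this requirement is met, and colour the sets of $a_n$ primes according to whether or not they are $n$-good for $\bfz$. Ramsey's theorem then gives the following conclusion.
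\begin{quote}
$(**)$ For each bounded $b$ there is a bounded $b'$ such that, for every $\bfz\in\calS(X)$, any set of $b'$ primes contains $b$ primes all of whose $a_n$-element subsets are $n$-good for $\bfz$.
\end{quote}

We begin by taking $\calF_m(\emptyset,\bfz)$ to be the set of components of $V$. Suppose that the families $\calF_n$ have been constructed, where $n\ge 1$, and let $B$ be a set of $a_{n-1}$ primes. Let $\calG$ be the union of the families $\calF_n(A,\bfz)$ with $A\subseteq B$. Define $\calF_{n-1}(B,\bfz)$ to consist of the irreducible components of dimension less than $n$ of the following sets:
\begin{enumerate}
\item[(a)] $Z\cap Z'$, for $Z,Z'\in\calG$, not necessarily distinct;
\item[(b)] $Z\cap\{\Delta_Z=0\}$, for $Z\in\calG$ of dimension $n$;
\item[(c)] $Z\cap Y$, for $Z\in\calG$ of dimension $n$, where $Y$ is a fixed hypersurface supplied by $(*)$ for the class of $\bfz$ modulo $q_B$, whenever $(*)$ applies to a point of that class.
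\end{enumerate}
By B\'ezout's inequality, these components are bounded in number and degree.

To check the requirement, fix $\bfz\in\calS(X)$. By $(**)$, it suffices to find an $(n-1)$-good set within a set of primes, of sufficiently large bounded size, all of whose $a_n$-element subsets $A$ are $n$-good. For each such $A$, choose $Z_A\in\calF_n(A,\bfz)$ containing $\bfz$. If some $Z_A$ has dimension less than $n$, then any $B\supseteq A$ of size $a_{n-1}$ is good by (a). If $Z_A\ne Z_{A'}$ for two sets with $\operatorname{card}(A\cup A')=a_n+1$, then any such $B\supseteq A\cup A'$ is good, again by (a).

Any two of the sets $A$ are joined by a chain of exchanges of single primes. In the remaining case, therefore, all the $Z_A$ are equal to a single variety $Z$ of dimension $n$. If $\Delta_Z(\bfz)=0$, then every $B$ is good by (b). If not, then $1\le|\Delta_Z(\bfz)|\le X^{O(1)}$, so only boundedly many of our primes divide $\Delta_Z(\bfz)$. Any $B$ avoiding them is good by (c). This completes the construction.

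\smallskip
\emph{Step 3: the count.} We first note that the integral points of a variety of bounded degree and dimension at most $n$ occupy $O(p^n)$ classes modulo a prime $p$. Indeed, any $n+1$ coordinates satisfy a non-zero polynomial relation of bounded degree on the variety. Expanding its coefficients in a basis over $\dbQ$, we obtain a primitive integral relation of bounded degree on the integral points. Modulo $p$, these relations define an algebraic set of bounded degree and dimension at most $n$, and this has $O(p^n)$ points.

Fix a set of primes of sufficiently large bounded size. Applying $(**)$ for each $n$ in turn, we find that for every $\bfz\in\calS(X)$ it has a subset $\{p_1,\ldots ,p_{a_0}\}$ all of whose $a_n$-element subsets are $n$-good for $\bfz$, for every $n$. There are boundedly many possible subsets, so we may fix one and count the points $\bfz$ associated with it.

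Let $a_n\le i<a_{n-1}$. Once $\bfz$ is known modulo $p_1\cdots p_i$, it is confined to boundedly many varieties of bounded degree and dimension at most $n$. There are thus $O(X^{n\eta})$ possibilities for $\bfz$ modulo $p_{i+1}$. Once $\bfz$ is known modulo $p_1\cdots p_{a_0}$, it is confined to boundedly many points. Hence $\operatorname{card}\calS(X)\ll X^\gamma$, where
\[
\gamma=\eta\sum_{n=1}^mn(a_{n-1}-a_n)=\eta\sum_{n=1}^ma_{n-1}\le \sum_{n=1}^m\delta_n+m(m+1)\eta .
\]
The lemma follows on taking $\eta$ sufficiently small.
\end{proof}

\section{The paucity estimates and further problems}
It remains to add up the exponents. Put $n_1=24(3d+5)$, and define
\begin{align*}
\alpha_n&=\min\bigl\{ 1,\ 2\bigl( (n-d-3)!\bigr)^{-1/n}\bigr\} &&(n\ge d+3),\\
\beta_n&=\min\bigl\{ 1,\ 72n^{-11/12}k^{-1/12+(3d+5)/n}\bigr\} &&(n\ge n_1).
\end{align*}
For smaller $n$, take $\alpha_n=1$ and $\beta_n=1$ respectively. The sequence $\beta_n$ is visibly non-increasing. So is $\alpha_n$, because $\log (j+1)\ge (\log j!)/(j+d+3)$ for $j\ge 0$.

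In the next two paragraphs, implied constants are absolute. For $n\ge n_1$ we have $k^{(3d+5)/n}\le k^{1/24}$, and for $n\ge (3d+5)\log k$ we have $k^{(3d+5)/n}\le e$. Hence
\begin{equation}\label{6.1}
\sum_{n_1\le n\le 2k}\beta_n\ll k^{-1/24}\bigl( (d+1)\log k\bigr)^{1/12}+k^{-1/12}(2k)^{1/12}\ll (d+1)^{1/12}.
\end{equation}

Next write $D=d+3$ and $n=D+j$. If $j\ge e\sqrt D$, then $j!\ge D^{j/2}$. If also $n<n_1$, then $n<72D$, and so $\alpha_n\le 2\exp\bigl(-j\log D/(144D)\bigr)$. Summing the geometric series, we obtain
\begin{equation}\label{6.2}
\sum_{1\le n<n_1}\alpha_n\le D+e\sqrt D+O\Bigl( \frac D{\log D}\Bigr) =d+O\Bigl( \frac{d+1}{\log (d+2)}\Bigr) .
\end{equation}

\begin{proof}[The proof of Theorem \ref{t1.1}]
Apply Lemma \ref{l5.1} with $m=2k$, $V=V_{k,d}$ and $\delta_n=\min\{\alpha_n,\beta_n\}$, taking $\calS$ to be the set of non-diagonal integral points of $V$. An irreducible subvariety that meets $\calS$ is non-diagonal, so the hypothesis on degrees follows from Lemmas \ref{l4.2} and \ref{l4.3}. By (\ref{6.1}) and (\ref{6.2}), we have $\delta_1+\ldots+\delta_{2k}+1\le\lambda_d$ when $C_1$ is large enough. Therefore
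\[
I_{k,d}(X)-T_k(X)\le\operatorname{card}\calS(X)\ll X^{\lambda_d}.\qedhere
\]
\end{proof}

\begin{proof}[The proofs of Corollaries \ref{c1.2} and \ref{c1.3}]
The first corollary follows from the identity $J_{k+1,k}(X)=I_{k+1,0}(X)$. For the second, observe that $\lambda_d\le d+O(k/\log k)$ for $0\le d<k$, with an absolute implied constant. If $C_3$ is large enough, the hypothesis thus gives $\lambda_d\le k-1$. It remains to recall that $T_k(X)=k!X^k+O(X^{k-1})$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t1.4}]
The system (\ref{1.1}) defines $W_{s,d}$ with $d=s-k-1$. Apply Lemma \ref{l5.1} to its non-diagonal integral points, taking $\delta_n=\beta_n$ with $s$ in place of $k$. The hypothesis holds by Lemma \ref{l4.3}. By (\ref{6.1}), the sum of the $\delta_n$ is at most an absolute constant times $d+1=s-k$.
\end{proof}

We end with two problems that we have not resolved. First, one expects that $I_{k,d}(X)-T_k(X)\ll X^C$, with $C$ independent of both $k$ and $d$. The term $d$ in our exponent cannot be removed merely by sharpening Lemma \ref{l4.2}. Indeed, let $d<k/2$ and let $\zeta$ be a primitive $(k-d)$-th root of unity. The points with
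\[
x_i=\zeta^i\xi,\quad y_i=\zeta^i\xi'\quad (1\le i\le k-d),\qquad x_i=y_i\quad (k-d<i\le k)
\]
form a non-diagonal linear subspace of $V_{k,d}$ of dimension $d+2$. This subspace has no positive points, and further progress along our lines would require degree bounds that take such a restriction into account.

Second, a non-diagonal solution of (\ref{1.1}) with $s=k+1$ generates $\gg X^2$ others. It is natural to ask whether $J_{k+1,k}(X)-T_{k+1}(X)\ll X^{2+\eps}$ for all large $k$. Our argument treats subvarieties of bounded dimension trivially, and so cannot decide this question.

\end{document}
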